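\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\parhead}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\ntr}{\overline{\operatorname{tr}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}
\title{Simulated Annealing for Spherical Spin Glasses with External Field:\\ Sharp Threshold, Universality, and Robustness}
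\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Huang, Mohanty, Rajaraman, and Wu proved that simulated annealing samples from spherical spin glasses with Gaussian disorder and no external field, up to the stochastic localization threshold. Their proof goes through a weak Poincar\'e inequality.

We determine exactly which Gaussian spherical mixed $p$-spin models, with an external field of any strength, satisfy a dimension-free weak Poincar\'e inequality. The answer is an explicit non-shattering condition, which holds at every temperature when the field is strong enough. Under this condition, simulated annealing with a constant number of temperatures reaches total variation error $\eps+e^{-\Omega(N)}$ in time $O(\log(N/\eps))$. The sampling guarantee holds for independent disorder with $2p$ moments in degree $p$. It also survives every adversarial perturbation of the Hamiltonian whose Hessian is bounded by a small constant.

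The proof is deterministic given four regularity properties of the Hamiltonian. We run the TAP iteration from the spin configuration itself to write the energy as a divergence. This yields smooth transport maps between temperatures.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $H$ be a function on the sphere $S_N=\sqrt N\cdot\Sp^{N-1}$. The standard way to sample from the Gibbs distribution, with density proportional to $e^{H}$, is to run Langevin diffusion. When $H$ is a random polynomial, this can take exponential time from the worst starting point, even at temperatures where almost all of the mass is well connected. \emph{Simulated annealing} tries to avoid the traps. It starts from the uniform distribution and, for $j=1,\dots,k$, runs the Langevin diffusion of $\frac jkH$ for time $T$.

\parhead{Spherical spin glasses.}
Fix $\gamma_1,\dots,\gamma_P\ge0$, with $\gamma_p>0$ for some $p\ge2$. The mixed $p$-spin Hamiltonian and its mixture function are
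\begin{equation}\label{eq:H}
H_N(\sigma)=\sum_{p=1}^P\frac{\gamma_p}{N^{(p-1)/2}}\sum_{I=(i_1\le\dots\le i_p)}\sqrt{n_I}\,J_I\,\sigma_{i_1}\cdots\sigma_{i_p},
\qquad \xi(r)=\sum_{p=1}^P\gamma_p^2r^p .
\end{equation}
Here $n_I$ is the number of distinct orderings of $I$. The $J_I$ are independent. Those of degree $p$ share a fixed law with mean $0$, variance $1$, and finite $2p$-th moment. Gaussian $J_I$ give the usual model, and the term $p=1$ is the \emph{external field}.

Huang, Mohanty, Rajaraman, and Wu \cite{HMRW24} treat Gaussian disorder with $\gamma_1=0$, under the condition
\begin{equation}\label{eq:SL}\tag{$\mathsf{SL}$}
\xi''(r)<(1-r)^{-2}\quad\text{for all }r\in[0,1).
\end{equation}
They show that annealing with $k,T=\mathrm{poly}(N)$ has total variation error $e^{-\Omega(N^{1/5})}$. They also explain that \eqref{eq:SL} is a barrier for stochastic localization, on which their proof rests, and they ask whether annealing works up to the shattering threshold. Gaussianity and the absence of a field enter their argument through a planted model. We give a different argument that needs none of these three assumptions.

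\subsection{Sampling from spherical spin glasses}

Our condition is that there exists $q\in[0,1)$ with
\begin{equation}\label{eq:NS}\tag{$\mathsf{NS}$}
\begin{gathered}
\xi'(q)=\frac q{(1-q)^2},\qquad \xi''(q)<\frac1{(1-q)^2},\\
\xi'(r)-\xi'(q)<\frac1{1-r}-\frac1{1-q}\quad\text{for all }r\in(q,1).
\end{gathered}
\end{equation}
The first part is the replica symmetric equation for the overlap, and the second says that this solution is strictly stable. The third excludes the dynamical transition of \cite{CHS93}. If $\gamma_1=0$, then $q=0$, and \eqref{eq:NS} says that $\xi''(0)<1$ and $\xi'(r)<r/(1-r)$ on $(0,1)$. This is the non-shattering condition of \cite{HMRW24}, made strict at $0$, and it is weaker than \eqref{eq:SL}.

\begin{theorem}[Informal, see Theorem~\ref{thm:main}]
Assume \eqref{eq:NS}. With high probability over $H_N$, simulated annealing with $O(1)$ temperatures and total time $O(\log(N/\eps))$ has total variation error at most $\eps+e^{-\Omega(N)}$. The Gibbs measure is $e^{-\Omega(N)}$-close to a measure with a dimension-free log-Sobolev inequality. Both statements hold simultaneously for all Hamiltonians $H_N+\Psi$ such that the Hessian of $\Psi$ is bounded by a small constant.
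\end{theorem}

Closeness to such a measure implies, by \cite[Section 4.1]{HMRW24}, the weak Poincar\'e inequality
\begin{equation}\label{eq:WPI}
\Var[\phi]\le C\,\E\|\nabla\phi\|^2+\eps_N\big(\operatorname{osc}(\phi)^2+\sup\|\nabla\phi\|^2\big)\quad\text{for all smooth }\phi:S_N\to\R,
\end{equation}
with $\eps_N=e^{-\Omega(N)}$. For this inequality our condition is exact.

\begin{theorem}[Proved in Section~\ref{sec:converse}]\label{thm:converse}
Let the disorder be Gaussian. Suppose that for some constant $C$ and some $\eps_N\to0$, the Gibbs measure of $H_N$ satisfies \eqref{eq:WPI} with probability tending to $1$. Then $\xi$ satisfies \eqref{eq:NS}.
\end{theorem}

\begin{remark}[External fields]
If $\xi'(1)>\xi''(1)$, then $\beta^2\xi$ satisfies \eqref{eq:NS} for every $\beta>0$ (Lemma~\ref{lem:mono}), so annealing samples at every temperature. For Gaussian disorder, a deterministic field of strength $\gamma_1$ is also covered: rotate, and absorb the fluctuation of the norm of the random field into $\Psi$.
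\end{remark}

\begin{remark}[Disorder and perturbations]
Our moment assumption is the one that Sawhney and Sellke \cite{SS24} show to be necessary and sufficient for almost sure universality of the ground state energy. The perturbation $\Psi$ may depend on $H_N$, need not be a polynomial, and may change energies by $\Omega(N)$.
\end{remark}

\subsection{Related work}

\parhead{Sampling from spherical spin glasses.}
Gheissari and Jagannath \cite{GJ19} proved worst-case rapid mixing at high enough temperature. Huang and Sellke \cite{HS23} proved it at low enough temperature when a strong field makes the landscape topologically trivial. Metastable states obstruct worst-case mixing in general \cite{BJ24}. Huang, Montanari, and Pham \cite{HMP24} reached \eqref{eq:SL} by algorithmic stochastic localization. The account in \cite[Section 1.2]{DHMR26}, from October 2026, still lists \eqref{eq:SL} as the best known threshold. Shattering and its consequences for stable samplers are studied in \cite{AMS23}.

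\parhead{The Sherrington--Kirkpatrick model.}
The whole high-temperature phase of this model at zero field was reached in 2026 \cite{Ope26,LSS26,HLY26,DHMR26}. As summarized in \cite{DHMR26}, one step of \cite{Ope26} compares the mean of a reweighted Gibbs measure with the TAP fixed point, with an error controlled by the Dirichlet form. Section~\ref{sec:corrector} is in a similar spirit. That work also uses stochastic localization and uniqueness of the TAP fixed point, and we use neither.

\parhead{Techniques.}
Our iteration is the spherical form of Bolthausen's \cite{Bol14}. Transport by a flow goes back to Moser \cite{Mos65}, and Kim and Milman \cite{KM12} used flows to build Lipschitz maps. Transport maps built from Schwinger--Dyson equations come from free probability and random matrix theory \cite{GS14,BFG15}. Lemma~\ref{lem:conc} is Chatterjee's concentration argument \cite{Cha07}. Appendix~\ref{app} relies on \cite{BCNS22,SS24} and adapts the decomposition into delocalized subspheres from \cite{SS24}.

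\subsection{Open problems}

We do not settle the conjecture, recalled in \cite{HMRW24}, that annealing is unnecessary.

\begin{problem}
Under \eqref{eq:NS}, does Langevin diffusion at a fixed temperature mix rapidly from the uniform distribution?
\end{problem}

Theorem~\ref{thm:converse} concerns dimension-free inequalities. It is not a hardness result for all algorithms, and it leaves the boundary of \eqref{eq:NS} open.

\begin{problem}
Does annealing sample in polynomial time if the second part of \eqref{eq:NS} is an equality and the other parts hold?
\end{problem}

\subsection{Organization}
Section~\ref{sec:overview} outlines the proof and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:transport} reduces sampling to the existence of certain vector fields, which we call correctors. Section~\ref{sec:main} states the main theorem and proves it from two propositions. These are established in Section~\ref{sec:corrector} and Appendix~\ref{app}. Section~\ref{sec:converse} proves Theorem~\ref{thm:converse}.

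\section{Technical overview}\label{sec:overview}

Rescale to the unit sphere by setting $h(x)=H_N(\sqrt Nx)/N$.

\parhead{Transport between temperatures.}
The flow of a vector field $u_\beta$ carries the measures proportional to $e^{N\beta h}$ into one another if $h+N^{-1}\dv u_\beta+\beta\ip{\nabla h,u_\beta}$ is constant in $x$. We solve this equation only up to $o(1)$, and only on a set of mass $1-e^{-cN}$. However, all derivatives of our solution are bounded independently of $N$. By interpolation, the error then has Hessian $o(1)$, which the curvature of the sphere absorbs. So the bulk of the Gibbs measure is a Lipschitz image of a positively curved measure. The remaining curvature absorbs $\Psi$. Since only leading-order information about $h$ is used, the argument is insensitive to the law of the disorder.

\parhead{Computing modulo divergences.}
Functions of the form $N^{-1}\dv u+\ip{\nabla h,u}+o(1)$ form an ideal, and we need to show that $h$ is constant modulo this ideal. We run the TAP iteration from $m^0=x$. Each increment $m^k-m^{k+1}$ obeys an integration by parts formula. This determines the inner products of the iterates and their energy differences in terms of one scalar, the radial derivative of $h$ at $x$. Condition \eqref{eq:NS} says that typically $\|m^k\|^2$ decreases all the way to $q$. After a constant number $K$ of steps, $m^K$ is then close to a point $m_*$ that does not depend on $x$.

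\parhead{The last step.}
To pass from $m^K$ to $m_*$, we invert a perturbation of the TAP Hessian. This leaves a vector $X$ of four unknown scalars, which satisfies $X\equiv MX$ for a matrix $M$ of small norm. Hence $X$ lies in the ideal, and so does $h$ minus a constant.

\section{Preliminaries}\label{sec:prelim}

\parhead{Notation.}
From now on we work on the unit sphere $\Sp\subset\R^N$, with uniform measure $\rho$. For $f:\Sp\to\R$, let $\mu_f$ be the probability measure proportional to $e^{Nf}d\rho$. Langevin diffusion on $S_N$ becomes the diffusion with generator $N^{-1}\Delta_\Sp+\ip{\nabla_{\rm sp}f,\nabla_{\rm sp}\,\cdot\,}$, with no change of time. We say that $\nu$ satisfies $\mathrm{LSI}(C)$ if $\Ent_\nu[\phi^2]\le\frac CN\E_\nu\|\nabla_{\rm sp}\phi\|^2$ for all smooth $\phi$. On $S_N$ this is a log-Sobolev inequality with constant $C$. We write $\ntr=N^{-1}\Tr$.

All objects are sequences indexed by $N$, possibly along a subsequence, and $N$ is taken large. Constants $c,C>0$ do not depend on $N$. Every $o(1)$ is uniform over the domain in question.

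\begin{definition}
Consider a smooth map from an open subset of $\Sp$, $\R$, or $\Sp\times\R$ to $\R$, $\R^N$, or $\R^{N\times N}$. It is \emph{tame} if the map and each of its derivatives are bounded uniformly in $N$. We use the Euclidean norm for vectors and the operator norm for matrices and multilinear maps.
\end{definition}

For a tame vector $V$ we write $DV$ for the Jacobian in $x$ of its $0$-homogeneous extension. We use the following elementary facts freely.
\begin{itemize}
\item Tameness is preserved by sums, products, compositions, derivatives, and $\ntr$. It is preserved by inversion when the inverse is bounded.
\item On any fixed ball, a polynomial of bounded degree and all its derivatives are bounded by a dimension-free multiple of its supremum on the unit ball. This follows by restricting to lines and polarizing.
\item The flow of a tame tangent field over bounded time is tame. So are its inverse and $N^{-1}$ times the logarithm of its Jacobian determinant.
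\item If a scalar $f$ is tame on all of $\Sp$ and $f=o(1)$, then $\|\nabla^2_{\rm sp}f\|=o(1)$. This is the Landau--Kolmogorov inequality along great circles.
\end{itemize}

\section{Transport and annealed Langevin diffusion}\label{sec:transport}

\begin{definition}
Let $f,f'$ be smooth functions with gradients bounded by $C$. We call $\mu_{f'}$ a \emph{$(C,c)$-surrogate} for $\mu_f$ if it satisfies $\mathrm{LSI}(C)$, and $f-f'$ is constant on a set $G$ with $\mu_f(G),\mu_{f'}(G)\ge1-e^{-cN}$.
\end{definition}

The two measures agree conditionally on $G$, so their total variation distance is at most $e^{-cN}$.

\begin{lemma}\label{lem:mix}
Suppose $\mu_f$ has a $(C,c)$-surrogate. Start its Langevin diffusion from a law $\nu_0\le e^{cN/2}\mu_f$. Then the law $\nu_t$ at time $t$ satisfies $d_{\rm TV}(\nu_t,\mu_f)\le C'\sqrt Ne^{-t/C'}+e^{-c'N}$, where $C',c'$ depend only on $C,c$.
\end{lemma}

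\begin{proof}
The distance is non-increasing in $t$, so assume $t\le N$. Let $\nu_t'$ be the law of the diffusion for $f'$ started from $\nu_0$. We have $\nu_s\le e^{cN/2}\mu_f$ for all $s$, and the two drifts agree almost everywhere on $G$. By Girsanov's theorem,
\[
\mathrm{KL}(\nu_t\|\nu_t')\le\frac N4\int_0^t\E_{\nu_s}\|\nabla_{\rm sp}(f-f')\|^2ds\le C^2N^2e^{-cN/2}.
\]
Since $\mathrm{KL}(\nu_0\|\mu_{f'})=O(N)$, the log-Sobolev inequality gives $\mathrm{KL}(\nu_t'\|\mu_{f'})=O(Ne^{-4t/C})$. Pinsker's inequality and the triangle inequality finish the proof.
\end{proof}

\begin{definition}\label{def:corr}
A tame function $h$ on $\Sp$ \emph{has a corrector at $\beta_1$} if there are an open interval $I\ni\beta_1$ and a constant $c>0$, together with a tame tangent field $u_\beta(x)$ and tame scalars $w_\beta(x)$, $e(\beta)$ on $\Sp\times I$, such that:
\begin{enumerate}[label=(\roman*)]
\item $R_\beta:=h+N^{-1}\dv u_\beta+\beta\ip{\nabla h,u_\beta}-e(\beta)$ is $o(1)$ on $\{(x,\beta):w_\beta(x)<4\}$;
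\item $\mu_{\beta h}(w_\beta\ge1)\le e^{-cN}$ for all $\beta\in I$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:transport}
Suppose $h$ has a corrector at every point of $(0,1]$. Then there are $C,c>0$ such that $\mu_{\beta(h+\psi)}$ has a $(C,c)$-surrogate for all $\beta\in[0,1]$ and all smooth $\psi$ with $\sup\|\nabla^2_{\rm sp}\psi\|\le c$.
\end{proposition}

\begin{proof}
Choose $\beta_0\in(0,1)$ with $\beta_0\|\nabla_{\rm sp}^2h\|\le1/4$. For $\beta\le\beta_0$, the Bakry--\'Emery criterion shows that $\mu_{\beta(h+\psi)}$ is its own surrogate.

Cover $[\beta_0,1]$ by finitely many of the intervals $I$. Take a partition $\beta_0=t_0<\dots<t_n=1$ with each piece inside one of them, and use that interval's $u,w,e$ on the piece. Let $\Phi_\beta$ be the flow of $u_\beta$, with $\Phi_{\beta_0}=\mathrm{id}$. By tameness, we can choose the partition independently of $N$ so that $w_s(\Phi_sx)$ varies by at most $1$ on each piece.

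Let $\chi$ be a smooth cutoff equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$, and put $\eps_s=\chi(w_s)R_s$. This function is tame and $o(1)$ on all of $\Sp$. The pullback $\tilde\mu_\beta$ of $\mu_{\beta h}$ under $\Phi_\beta$ equals $\mu_{\Lambda_\beta}$, where
\[
\Lambda_\beta=\beta h\circ\Phi_\beta+N^{-1}\log\operatorname{Jac}\Phi_\beta,\qquad \partial_\beta\Lambda_\beta=R_\beta\circ\Phi_\beta+e(\beta).
\]

Fix $\beta>\beta_0$ and add it to the partition. For a piece $[t,t']\subseteq[\beta_0,\beta]$, let $E$ be the set of $x$ with $w_s(\Phi_sx)\le2$ for all $s\in[t,t']$. By (ii), $E$ has mass at least $1-e^{-cN}$ under both $\tilde\mu_t$ and $\tilde\mu_{t'}$. On $E$,
\[
\Lambda_{t'}-\Lambda_t=\text{const}+\int_t^{t'}\eps_s\circ\Phi_s\,ds=\text{const}+o(1).
\]
Hence $\tilde\mu_{t'}(B)\le e^{o(N)}\tilde\mu_t(B)+e^{-cN}$ for every set $B$, and likewise with $t,t'$ exchanged. There are boundedly many pieces. So the intersection $\tilde G$ of the sets $E$ has mass at least $1-e^{-cN/2}$ under both $\tilde\mu_\beta$ and $\mu_{\beta_0h}$. Define
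\[
\Lambda=\beta_0h+\int_{\beta_0}^\beta\eps_s\circ\Phi_s\,ds .
\]
Then $\Lambda-\Lambda_\beta$ is constant on $\tilde G$, $\mu_\Lambda(\tilde G)\ge1-e^{-cN/3}$, and $\|\nabla^2_{\rm sp}\Lambda\|\le1/4+o(1)$.

Now suppose $\|\nabla_{\rm sp}^2\psi\|\le c'$. As $\psi$ has a critical point, its gradient and oscillation are $O(c')$. For small $c'$, the Hessian of $\Lambda+\beta\psi\circ\Phi_\beta$ therefore has norm at most $1/2$, and the Gibbs measure of this function satisfies $\mathrm{LSI}(8)$ by Bakry--\'Emery. Its image under the Lipschitz map $\Phi_\beta$ satisfies $\mathrm{LSI}(C)$. This image is the surrogate, with $G=\Phi_\beta(\tilde G)$, because tilting by $\psi$ multiplies the mass of $G^c$ by at most $e^{O(c'N)}$.
\end{proof}

\section{Sampling from spherical $p$-spin models}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $H_N$ be as in \eqref{eq:H}, with $\xi$ satisfying \eqref{eq:NS}. There are $C,c>0$, depending only on $\xi$ and the laws of the disorder, such that the following holds with probability $1-o(1)$. For Gaussian disorder, and for bounded disorder, the probability is at least $1-e^{-cN}$.

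Let $\Psi:S_N\to\R$ be any smooth function with $\sup\|\nabla_{\rm sp}^2\Psi\|\le c$. For $\beta\in[0,1]$, let $\pi_\beta$ be the Gibbs distribution of $\beta(H_N+\Psi)$.
\begin{enumerate}[label=(\alph*)]
\item $\pi_\beta$ is within total variation distance $e^{-cN}$ of a measure with log-Sobolev constant $C$.
\item From any initial law $\nu_0\le e^{cN}\pi_\beta$, Langevin diffusion for $\pi_\beta$ has total variation error at most $C\sqrt Ne^{-t/C}+e^{-cN}$ at time $t$.
\item Simulated annealing for $H_N+\Psi$, with $k\ge C$ stages of length $T$, outputs a law within total variation distance $k(C\sqrt Ne^{-T/C}+e^{-cN})$ of $\pi_1$.
\end{enumerate}
\end{theorem}

We first isolate the properties of the Hamiltonian that the proof uses. The Crisanti--Sommers value of a mixture $\xi$ is
\begin{equation}\label{eq:CS}
\mathsf P(\xi)=\inf_\zeta\frac12\Big\{\int_0^1\xi'(r)\zeta(r)\,dr+\int_0^{\hat q}\frac{dr}{\hat\zeta(r)}+\log(1-\hat q)\Big\},\qquad\hat\zeta(r)=\int_r^1\zeta .
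\end{equation}
The infimum is over distribution functions $\zeta$ on $[0,1]$ with $\zeta(\hat q)=1$ for some $\hat q<1$.

\begin{definition}\label{def:reg}
A deterministic sequence of polynomials $h:\R^N\to\R$, of degree at most $P$ and with $h(0)=0$, is \emph{regular} for $\xi$ if the following hold.
\begin{enumerate}[label=(R\arabic*)]
\item $\sup_{\|x\|\le1}|h(x)|=O(1)$.
\item For each $n$, uniformly over $y_1,\dots,y_n$ in the unit ball,
\[
\ntr\big(\nabla^2h(y_1)\cdots\nabla^2h(y_n)\big)=\sum_{\varpi}\prod_{\{i,j\}\in\varpi}\xi''(\ip{y_i,y_j})+o(1),
\]
where $\varpi$ ranges over the non-crossing pairings of $\{1,\dots,n\}$.
\item For all $\beta,t\in\R$, we have $\frac1N\log\int e^{N(\beta h+t\ip{x,\nabla h})}d\rho\to\mathsf P\big(\sum_p\gamma_p^2(\beta+tp)^2r^p\big)$.
\item If $\gamma_1=0$, then $\nabla h(0)=0$ and $\|\nabla^2h(0)\|\le2\sqrt{\xi''(0)}+o(1)$. If $\gamma_1>0$, then for each $r\in(0,1)$ with $r\xi''(r)<\xi'(r)$, we have $\max_{\|m\|^2=r}h(m)\to\sqrt{r\xi'(r)}$, and for some $c_r>0$,
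\begin{equation}\label{eq:pair}
M_r(h):=\max_{\|m\|^2=\|m'\|^2=r}\big\{h(m)+h(m')+c_r\|m-m'\|^2\big\}\le2\sqrt{r\xi'(r)}+o(1).
\end{equation}
\end{enumerate}
\end{definition}

If $h$ is regular for $\xi$ and $\beta>0$, then $\beta h$ is regular for $\beta^2\xi$. The error in (R2) is a polynomial of bounded degree in the $y_i$, so (R2) extends to every fixed ball.

\begin{proposition}[Proved in Appendix~\ref{app}]\label{prop:reg}
Let $h_N(x)=H_N(\sqrt Nx)/N$. There are sets $E_{j,N}$ of polynomials such that:
\begin{enumerate}[label=(\roman*)]
\item for each $j$, $\Pr[h_N\notin E_{j,N}]$ is $o(1)$, and is at most $e^{-c_jN}$ for Gaussian or bounded disorder;
\item if $j_N\to\infty$, then any sequence chosen from the sets $E_{j_N,N}$ is regular for $\xi$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Proved in Section~\ref{sec:corrector}]\label{prop:corr}
If $h$ is regular for $\xi$ and \eqref{eq:NS} holds, then $h$ has a corrector at $1$.
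\end{proposition}

\begin{lemma}\label{lem:mono}
If $\xi$ satisfies \eqref{eq:NS}, then so does $\beta^2\xi$ for $\beta\in(0,1]$. For $\beta$ near $1$, the first two parts of \eqref{eq:NS} hold for $\beta^2\xi$ at a point $q_\beta$ that is smooth in $\beta$. If $\xi'(1)>\xi''(1)$, then $\beta^2\xi$ satisfies \eqref{eq:NS} for all $\beta>0$.
\end{lemma}

\begin{proof}
The case $\gamma_1=0$ is immediate, so let $\gamma_1>0$. The function $\xi'(s)-s\xi''(s)$ is non-increasing, so it is positive on an initial interval of $(0,1)$. On this interval, both $s/\xi'(s)$ and $s/((1-s)^2\xi'(s))$ have positive derivative, and both vanish at $0$. The first two parts of \eqref{eq:NS} for $\beta^2\xi$ at $s$ say that $s$ lies in this interval and that the second function equals $\beta^2$ at $s$. With $r=s+(1-s)u$, the third part becomes
\[
(1-u)\,\frac s{\xi'(s)}\int_0^1\xi''\big(s+(1-s)uv\big)\,dv<1\quad\text{for all }u\in(0,1).
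\]
The left side is non-decreasing in $s$, which gives the first claim. The second is the inverse function theorem. If $\xi'(1)>\xi''(1)$, the interval is all of $(0,1)$ and the left side is at most $\xi''(1)/\xi'(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First take a regular sequence $h$. For $\beta_1\in(0,1]$, Lemma~\ref{lem:mono} lets us apply Proposition~\ref{prop:corr} to $\beta_1h$. After rescaling, this gives a corrector for $h$ at $\beta_1$. Now apply Proposition~\ref{prop:transport} with $\psi(x)=\Psi(\sqrt Nx)/N$. This gives (a), and Lemma~\ref{lem:mix} gives (b).

For (c), note that $\pi_{(j-1)/k}\le e^{O(N/k)}\pi_{j/k}$. If $k$ is at least a large constant, then (b) applies to stage $j$ started from $\pi_{(j-1)/k}$. Markov kernels contract total variation, so the errors of the stages add.

For random $H_N$, we claim that for some $j$, the conclusion holds with $(C,c)=(j,1/j)$ on all of $E_{j,N}$ and for all large $N$. Otherwise we could choose counterexamples in $E_{j,N_j}$ with $N_j$ increasing. They would form a regular sequence, contradicting the above. Proposition~\ref{prop:reg}(i) now gives the stated probabilities.
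\end{proof}

\subsection{Static consequences of regularity}

Write $\mu=\mu_h$ and $\lambda(x)=1+\ip{x,\nabla h(x)}$. We say that $f$ \emph{concentrates at} $f_*$ if for every $\eps>0$ there is $c>0$ with $\mu(|f-f_*|>\eps)\le e^{-cN}$.

\begin{lemma}\label{lem:energy}
If $h$ is regular, then $h$ and $\lambda$ concentrate at numbers $e_*$ and $\lambda_*$ that depend only on $\xi$. Under \eqref{eq:NS},
\[
e_*=\xi(1)-\xi(q),\qquad\lambda_*=1+\xi'(1)-q\xi'(q)=\xi'(1)-\xi'(q)+\frac1{1-q}.
\]
\end{lemma}

\begin{proof}
The limit in (R3) is convex in $(\beta,t)$. It is also an infimum of quadratics with uniformly bounded Hessians, so it is differentiable. The Chernoff bound gives concentration of $(h,\lambda-1)$ at its gradient at $(1,0)$.

Assume \eqref{eq:NS} and let $\zeta_q=\mathbf 1_{[q,1]}$. The functional in \eqref{eq:CS} is convex in $\zeta$. Its derivative at $\zeta_q$ in the direction $\zeta-\zeta_q$ is
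\[
\frac12\int_0^1(\zeta-\zeta_q)(r)\Big[\xi'(r)-\int_0^r\hat\zeta_q^{-2}\Big]dr .
\]
For $r<q$ the bracket is $\xi'(r)-r/(1-q)^2$. This is nonnegative by convexity of $\xi'$ and the first two parts of \eqref{eq:NS}. For $r>q$ the bracket is negative by the third part. So the derivative is nonnegative and $\zeta_q$ is a minimizer. The gradient may then be computed with $\zeta=\zeta_q$ fixed, which gives the formulas.
\end{proof}

Under \eqref{eq:NS}, set
\[
a=1-q,\qquad\vartheta=a^{-2}-\xi''(q)>0,\qquad\kappa_*=a^{-1}+a\xi''(q),\qquad\varkappa=\vartheta+a\xi'''(q).
\]

\begin{lemma}[The TAP point]\label{lem:tap}
Let $h$ be regular and assume \eqref{eq:NS}. There is $m_*\in\R^N$ with $\|m_*\|^2=q$ such that
\begin{gather*}
h(m_*)=a\xi'(q)+o(1),\qquad\nabla h(m_*)=\kappa_*m_*+o(1),\\
A_*:=\kappa_*I-\nabla^2h(m_*)+2\varkappa\,m_*m_*^\top\succeq cI,
\end{gather*}
and $h(m)\le h(m_*)-c\|m-m_*\|^2$ whenever $\|m\|^2=q$. The same holds for $(\beta h,\beta^2\xi,q_\beta)$, uniformly for $\beta$ near $1$, with $m_*$ tame in $\beta$.
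\end{lemma}

\begin{proof}
If $\gamma_1=0$, take $m_*=0$. Then $A_*\succeq\big((1-\sqrt{\xi''(0)})^2-o(1)\big)I$.

Let $\gamma_1>0$, and let $m_r$ maximize $h$ on $\{\|m\|^2=r\}$. By (R4), $h(m)\le h(m_q)-c_q\|m-m_q\|^2+o(1)$ when $\|m\|^2=q$. Third derivatives are bounded, so the spherical Hessian at $m_q$ is at most $-c_qI$. For $r$ near $q$, the function $x\mapsto h(\sqrt r\,x)$ is therefore strongly concave on a cap of fixed radius around $m_q/\sqrt q$. Outside the cap of half that radius, it is below its maximum by a constant. So $m_r$ is unique and $h(m)\le h(m_r)-c\|m-m_r\|^2$ on $\{\|m\|^2=r\}$. The size of this neighborhood of $q$ depends only on $q$, $c_q$, $P$, and the bound in (R1). By the implicit function theorem, $m_r$ is tame in $r$. Put $m_*=m_q$.

We have $\nabla h(m_r)=\kappa_N(r)m_r$, where $\kappa_N(r)=2\frac d{dr}h(m_r)$. The functions $h(m_r)$ are tame and converge pointwise to $\sqrt{r\xi'(r)}$, so their derivatives converge locally uniformly. Thus $\kappa_N$ converges in $C^1$ to $\kappa=1/Y+\xi''Y$, where $Y(r)=\sqrt{r/\xi'(r)}$. Since $Y(q)=a$ and $Y'(q)>0$, we get $\kappa(q)=\kappa_*$ and $\varkappa-\kappa'(q)=\vartheta(1+Y'(q))>0$.

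Let $n=\partial_rm_r$ at $r=q$. This vector is bounded, and $\ip{n,m_*}=1/2$. Differentiating the equation for $\nabla h(m_r)$ gives $A_*n=(\varkappa-\kappa'(q))m_*+o(1)$. So for $v\perp m_*$,
\[
\ip{v+tn,A_*(v+tn)}=\ip{v,A_*v}+\tfrac12(\varkappa-\kappa'(q))t^2+o(\|v\|^2+t^2).
\]
The first term is at least $c\|v\|^2$ by the bound on the spherical Hessian. Hence $A_*\succeq cI$. For $\beta$ near $1$, use $m_{q_\beta}$ in the same way.
\end{proof}

\section{Constructing the corrector}\label{sec:corrector}

Throughout this section $h$ is regular. We assume \eqref{eq:NS} only from Section~\ref{sec:close} on.

\subsection{Calculus modulo divergences}

Let $g(x)=\lambda(x)x-\nabla h(x)$, so that $\ip{x,g}=1$. For a tame vector $V$, define
\[
\cS V=\ip{V,g}-\ntr(DV).
\]
The tangent field $u=V-\ip{x,V}x$ has divergence $\Tr DV-(N-1)\ip{x,V}$. Therefore
\begin{equation}\label{eq:stein}
N^{-1}\dv u+\ip{\nabla h,u}=-\cS V+O(1/N).
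\end{equation}

\begin{definition}
Fix an open set $\cU\subseteq\Sp$. For tame scalars $f,f'$ on $\cU$, write $f\equiv f'$ if $f-f'=\cS V+o(1)$ for some tame $V$ on $\cU$. A tame vector $d$ \emph{has kernel} $T$, where $T$ is a tame matrix, if $\ip{V,d}\equiv\ntr(T\,DV)$ for every tame $V$.
\end{definition}

For a tame scalar $f$ we have $f\,\cS V=\cS(fV)+O(1/N)$. So congruences may be multiplied by tame scalars and substituted into polynomials, and kernels are linear over tame scalars. The vector $g$ has kernel $I$. If $f\equiv0$ and $m$ is a tame vector, then $fm$ has kernel $0$.

Put $\ell=\lambda-\lambda_*$.

\begin{lemma}\label{lem:conc}
If $f\equiv0$ on $\{|\ell|<\eta\}$ for some constant $\eta>0$, then $f$ concentrates at $0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:energy} we may multiply $f$ by a cutoff in $\ell$, and assume $f=\cS V+o(1)$ on all of $\Sp$. By \eqref{eq:stein} and integration by parts,
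\[
\E_\mu[fe^{tNf}]=\E_\mu\big[(t\ip{u,\nabla f}+o(1))e^{tNf}\big].
\]
Integrating in $t$ gives $\log\E_\mu e^{tNf}\le CNt^2+o(N)|t|$. Now apply the Chernoff bound.
\end{proof}

\subsection{The TAP iteration started from the configuration}

Fix $K\ge0$. Starting from $q_0=1$, $a_0=b_0=0$, and $m^0=x$, define for $0\le k\le K$
\begin{equation}\label{eq:iter}
\begin{gathered}
a_{k+1}=1-q_{k+1}=\frac1{\lambda-\xi'(1)+\xi'(q_k)},\\
m^{k+1}=a_{k+1}\big(\nabla h(m^k)-b_km^{k-1}\big),\qquad b_k=a_k\,\xi''(\ip{m^k,m^{k-1}}).
\end{gathered}
\end{equation}
Terms with a negative index are omitted. All these quantities are functions of $x$, and $q_k$ depends on $x$ only through $\lambda$.

Assume that the denominators in \eqref{eq:iter} are positive at $\lambda=\lambda_*$. Then for a small constant $\eta_K$, everything is tame on $\{|\ell|<2\eta_K\}$. We work on $\cU_K=\{|\ell|<\eta_K\}$. When needed, we extend these maps to tame maps on $\Sp$ using a cutoff in $\ell$.

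Let $W_k=\nabla^2h(m^k)$, and define
\[
\omega_0=I,\qquad\omega_{k+1}=a_{k+1}(W_k\omega_k-b_k\omega_{k-1}).
\]
Differentiating a scalar coefficient contributes a matrix of rank one. So $Dm^k-\omega_k$ has bounded rank and bounded norm, and we may replace $Dm^k$ by $\omega_k$ inside $\ntr$.

A \emph{letter} is a finite sum $Z=\sum_if_i\nabla^2h(y_i)$, with tame scalars $f_i$ and tame vectors $y_i$. For two letters, set $(Z,Z')=\sum_{i,j}f_if_j'\,\xi''(\ip{y_i,y_j'})$. Derivatives and integrals of polynomials of bounded degree are given by exact finite difference and quadrature formulas. Hence $\nabla^3h(y)[U]$ is a letter, with
\[
\big(\nabla^3h(y)[U],\nabla^2h(y')\big)=\xi'''(\ip{y,y'})\ip{U,y'}.
\]
Likewise, integrals of such matrices along segments, with polynomial weights, are letters, and $(\cdot,\cdot)$ commutes with these integrals. A matrix has \emph{degree at most $j$} if it is a finite combination, with tame scalar coefficients, of products of at most $j$ letters.

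\begin{lemma}\label{lem:wick}
Let $T$ have degree at most $j$, let $k\ge j$, and let $Z$ be a letter. The following hold up to $o(1)$.
\begin{enumerate}[label=(\roman*)]
\item $\ntr(T\omega_k)=0$ if $k>j$. Also, $\ntr(\omega_k^\top\omega_k)=\prod_{i<k}a_{i+1}^2(W_i,W_i)$.
\item $\ntr(TZ\omega_k)=a_k(Z,W_{k-1})\,\ntr(T\omega_{k-1})$.
\item Let $a>0$ be a constant and $W$ a letter with $a^2(W,W)\le1-c$. Let $A\succeq cI$ be a tame symmetric matrix that differs from $(a^{-1}+a(W,W))I-W$ by a matrix of bounded rank. Then $S=TA^{-1}$ satisfies
\[
\ntr(SZ\omega_k)=a(Z,W)\,\ntr(S\omega_k)+a_k(Z,W_{k-1})\,\ntr(S\omega_{k-1}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to consider a subsequence of $N$, and points $x$, along which all scalars and inner products involved converge. By (R2), the letters converge in moments to a semicircular family with covariance $(\cdot,\cdot)$. Realize this family on the full Fock space with vacuum $\Omega$ \cite{VDN92}. Thus $Z=L_Z+L_Z^*$, where $L_Z$ raises the tensor degree by one, $L_Z^*\Omega=0$, and $L_Z^*L_{Z'}=(Z,Z')$. The trace $\ntr(TX)$ becomes $\ip{T^*\Omega,X\Omega}$, and $T^*\Omega$ has no component of degree above $j$.

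Since $b_k=a_k(W_k,W_{k-1})$, induction gives $\omega_k\Omega=a_kL_{W_{k-1}}\omega_{k-1}\Omega$. This is a tensor of degree exactly $k$, and (i) follows. Next,
\[
Z\omega_k\Omega=L_Z\omega_k\Omega+a_k(Z,W_{k-1})\,\omega_{k-1}\Omega .
\]
The first term has degree $k+1>j$, which gives (ii).

For (iii), let $L=L_W$, so that $\|aL\|<1$. The limit of $A$ is $a^{-1}(1-aL^*)(1-aL)$. By polynomial approximation of $1/t$ on a compact subinterval of $(0,\infty)$, the limit of $A^{-1}$ is $a(1-aL)^{-1}(1-aL^*)^{-1}$. In the limit, therefore,
\[
A^{-1}L_Z\omega_k\Omega=a(1-aL)^{-1}L_Z\omega_k\Omega+a(Z,W)A^{-1}\omega_k\Omega .
\]
The first term on the right has only components of degree above $k$, so it is orthogonal to $T^*\Omega$.
\end{proof}

Let $d^k=m^k-m^{k+1}$ and $\kappa_k=a_{k+1}^{-1}+b_k$. Also let $B(r)=\xi'(r)+(1-r)\xi''(r)$, so that $B'(r)=(1-r)\xi'''(r)$.

\begin{lemma}\label{lem:amp}
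On $\cU_K$, for $0\le k\le K$:
\begin{enumerate}[label=(\alph*)]
\item $d^k$ has a kernel $T_k$ of degree at most $k$;
\item $\ip{m^i,m^j}\equiv q_j$ for $0\le i\le j\le k+1$, and hence $\kappa_k\equiv\lambda-\xi'(1)+B(q_k)$;
\item $h(x)-h(m^k)\equiv\int_{q_k}^1(1-r)\xi''(r)\,dr$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $d^0=a_1g$, so $T_0=a_1I$. Also $\ip{x,d^0}=a_1$ and $\ip{m^1,d^0}\equiv a_1\ntr(\omega_1)\equiv0$. This proves the case $k=0$.

Let $k\ge1$ and assume the claims for smaller indices. Put
\[
\Delta=q_{k-1}-q_k,\qquad r_t=q_k+t\Delta,\qquad y_t=m^k+td^{k-1},\qquad W=\int_0^1\nabla^2h(y_t)\,dt .
\]
For $j\le k-1$ we have $\ip{y_t,m^j}\equiv r_t$ and $\ntr(T_{k-1}\omega_j)\equiv\ip{m^j,d^{k-1}}\equiv\Delta$. Up to bounded rank, $Dy_t=(1-t)\omega_k+t\omega_{k-1}$. So Lemma~\ref{lem:wick}(ii) gives, for every letter $Z$,
\begin{equation}\label{eq:ons}
\ntr(T_{k-1}Z\,Dy_t)\equiv\Delta\big[(1-t)a_k(Z,W_{k-1})+ta_{k-1}(Z,W_{k-2})\big].
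\end{equation}
Note that $(1-t)a_k+ta_{k-1}=1-r_t$. All expressions below are polynomial in $t$, so we may integrate congruences over $t$.

\emph{Part (a).} For tame $V$, we have $D(WV)=W\,DV+\int_0^1\nabla^3h(y_t)[V]\,Dy_t\,dt$. By \eqref{eq:ons},
\[
\ip{V,Wd^{k-1}}=\ip{WV,d^{k-1}}\equiv\ntr(T_{k-1}W\,DV)+\ip{V,f_1m^{k-1}+f_2m^{k-2}},
\]
where
\[
f_1=\Delta a_k\int_0^1(1-t)\xi'''(r_t)\,dt,\qquad f_2=\Delta a_{k-1}\int_0^1t\,\xi'''(r_t)\,dt .
\]
These satisfy $f_1+f_2=B(q_{k-1})-B(q_k)$. Now $Wd^{k-1}=\nabla h(m^{k-1})-\nabla h(m^k)$. Using \eqref{eq:iter}, we see that the vector
\[
-a_{k+1}^{-1}m^{k+1}+a_k^{-1}m^k-(b_k+f_1)m^{k-1}+(b_{k-1}-f_2)m^{k-2}
\]
has kernel $T_{k-1}W$. Its coefficients sum to $\kappa_{k-1}-\kappa_k-f_1-f_2$. This is congruent to $0$, because $\ip{m^k,m^{k-1}}\equiv q_k$ is already known. So the vector equals $a_{k+1}^{-1}d^k$, plus a tame combination of $d^{k-1}$ and $d^{k-2}$, plus a vector with kernel $0$. Hence $d^k$ has a kernel $T_k$, and $T_k-a_{k+1}T_{k-1}W$ has degree at most $k-1$.

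\emph{Part (b).} By Lemma~\ref{lem:wick}(i), $\ip{m^{k+1},d^j}\equiv0$ for $j\le k$. So the inner products $\ip{m^i,m^{k+1}}$, for $i\le k+1$, are all congruent. By Lemma~\ref{lem:wick}(i) and (ii),
\[
\ip{m^k,d^k}\equiv a_{k+1}a_k(W,W_{k-1})\Delta\equiv a_{k+1}a_k\big(\xi'(q_{k-1})-\xi'(q_k)\big)=a_{k+1}-a_k .
\]
Thus $\ip{m^k,m^{k+1}}\equiv q_{k+1}$.

\emph{Part (c).} Apply \eqref{eq:ons} with $Z=\nabla^2h(y_t)$ to get
\[
h(m^{k-1})-h(m^k)=\int_0^1\ip{\nabla h(y_t),d^{k-1}}\,dt\equiv\Delta\int_0^1(1-r_t)\xi''(r_t)\,dt.\qedhere
\]
\end{proof}

\subsection{From the last iterate to the TAP point}\label{sec:close}

Now assume \eqref{eq:NS}. At $\lambda=\lambda_*$ we have $q_{k+1}=\varphi(q_k)$, where
\[
\varphi(r)=1-\big(a^{-1}+\xi'(r)-\xi'(q)\big)^{-1}.
\]
This map is non-decreasing on $[q,1]$, fixes $q$, and satisfies $\varphi(r)<r$ on $(q,1]$. So the iteration is defined for every $K$, and
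\begin{equation}\label{eq:qk}
q_k\downarrow q\quad\text{at }\lambda=\lambda_*.
\end{equation}
For $K\ge1$, put $z=m^K-m_*$ and $z'=m^{K-1}-m_*$.

\begin{lemma}\label{lem:close}
There is $\eta>0$, independent of $K$, such that $h\equiv\xi(1)-\xi(q)$ on
\[
\cU=\cU_K\cap\{|\ell|,\|z\|,\|z'\|<\eta\}.
\]
\end{lemma}

\begin{proof}
Let $s=\|z\|^2$ and $\alpha=2\ip{m_*,z}$. Since $m_*$ does not depend on $x$, we have $\ip{m_*,d^{K-1}}\equiv0$. Together with Lemma~\ref{lem:amp}(b), this gives
\begin{equation}\label{eq:gram}
2\ip{m_*,z'}\equiv\alpha,\qquad\ip{z,z'}\equiv s,\qquad q_K\equiv q+\alpha+s .
\end{equation}

\emph{Step 1: a candidate kernel for $z$.} Put
\begin{gather*}
y_t=m_*+tz,\qquad W=\int_0^1\nabla^2h(y_t)\,dt,\\
\bar\kappa=a^{-1}+a(W,W),\qquad A=\bar\kappa I-W+2\varkappa\,m_*m_*^\top .
\end{gather*}
Then $(W,W)=\xi''(q)+O(\eta)$ and $A=A_*+O(\eta)$, with constants independent of $K$. For small $\eta$ we have $A\succeq cI$, and Lemma~\ref{lem:wick}(iii) applies. With all integrals over $[0,1]$, define
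\begin{gather*}
c_0=a\iint t\,\xi'''(\ip{y_t,y_u})\,dt\,du,\qquad c_1=a\iint tu\,\xi'''(\ip{y_t,y_u})\,dt\,du,\\
c_2=a_K\int t\,\xi'''(\ip{y_t,m^{K-1}})\,dt,\qquad\bar m=c_0m_*+c_1z .
\end{gather*}
The vector $d=a_{K+1}^{-1}d^K+(sc_2-b_K)d^{K-1}$ has a kernel $T$ of degree at most $K$. Let
\[
S=TA^{-1},\qquad\delta_1=\ntr(S\omega_K)-s,\qquad\delta_2=\ntr(S\omega_{K-1})-s .
\]
By Lemma~\ref{lem:tap}, $Wz=\nabla h(m^K)-\kappa_*m_*+o(1)$. By \eqref{eq:iter}, $\nabla h(m^K)=\kappa_Km^K-a_{K+1}^{-1}d^K+b_Kd^{K-1}$. Therefore
\begin{equation}\label{eq:Az}
Az=d-s(\bar m+c_2m^{K-1})+e_1z+e_2m_*+o(1),
\end{equation}
where
\[
e_1=\bar\kappa-\kappa_K+s(c_1+c_2),\qquad e_2=\kappa_*+\varkappa\alpha-\kappa_K+s(c_0+c_2).
\]

Let $V$ be tame and $U=A^{-1}V$. Up to bounded rank, $DU=A^{-1}DV+A^{-1}Z\omega_K$, where $Z=\int t\,\nabla^3h(y_t)[U]\,dt$. This letter satisfies $a(Z,W)=\ip{U,\bar m}$ and $a_K(Z,W_{K-1})=c_2\ip{U,m^{K-1}}$. Pair \eqref{eq:Az} with $U$, use $\ip{U,d}\equiv\ntr(T\,DU)$, and apply Lemma~\ref{lem:wick}(iii). The result is
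\begin{equation}\label{eq:key}
\ip{V,z}\equiv\ntr(S\,DV)+\big\langle A^{-1}V,\ \delta_1\bar m+\delta_2c_2m^{K-1}+e_1z+e_2m_*\big\rangle .
\end{equation}

We need one more relation. By Lemma~\ref{lem:amp}(b), $\ntr(T\omega_K)\equiv\ip{m^K,d}\equiv1-a_K/a_{K+1}$. On the other hand $T=SA$, so Lemma~\ref{lem:wick}(iii) with $Z=W$ gives
\[
\ntr(T\omega_K)\equiv a^{-1}(s+\delta_1)-a_K(W,W_{K-1})(s+\delta_2).
\]
Thus
\begin{equation}\label{eq:e3}
e_3:=\frac sa-a_K(W,W_{K-1})s+\frac{a_K}{a_{K+1}}-1\equiv-\frac{\delta_1}a+a_K(W,W_{K-1})\delta_2 .
\end{equation}

\emph{Step 2: the scalars $e_1,e_2,e_3$.} Recall that $a_K=1-q_K$ and $a_{K+1}^{-1}=\ell+a^{-1}+\xi'(q_K)-\xi'(q)$. Substituting \eqref{eq:gram} shows that each $e_i$ is congruent to a polynomial $\hat e_i(\ell,\alpha,s)$ whose coefficients do not depend on $K$. In this substitution, $\kappa_K$ becomes $\ell+\kappa_*+B(q+\alpha+s)-B(q)$.

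We claim that $\hat e_i(0,0,s)=0$ for all $s$. When $\ell=\alpha=0$, the substitution reads $\ip{y_t,y_u}=q+tus$, $\ip{y_t,m^{K-1}}=q+ts$, and $a_K=a-s$. For any polynomial $F$ we have $\iint tF(tu)\,dt\,du=\int(1-t)F(t)\,dt$, and hence
\begin{equation}\label{eq:id}
sa\iint tF(q+tus)\,dt\,du+s(a-s)\int tF(q+ts)\,dt=\int_q^{q+s}(1-r)F(r)\,dr .
\end{equation}
With $F=\xi'''$, this says $s(c_0+c_2)=B(q+s)-B(q)$, so $\hat e_2=0$. Integration by parts in $u$ gives
\[
s(c_0-c_1)=a\iint\xi''(q+tus)\,dt\,du-a\xi''(q)=\bar\kappa-\kappa_*,
\]
so $\hat e_1=\hat e_2=0$. Finally, $s(W,W_{K-1})=\xi'(q+s)-\xi'(q)$, so $\hat e_3=s/a+(a-s)/a-1=0$. This proves the claim.

At $s=0$ we have
\begin{align*}
\hat e_2&=\varkappa\alpha-\ell-B(q+\alpha)+B(q)=-(\ell-\vartheta\alpha)+O(\alpha^2),\\
\hat e_3&=(a-\alpha)\big(\ell+a^{-1}+\xi'(q+\alpha)-\xi'(q)\big)-1=a(\ell-\vartheta\alpha)+O(\ell^2+\alpha^2).
\end{align*}
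Let $X=(\delta_1,\delta_2,\ell,\alpha)$. Write $O(\eta)X$ for a combination of the entries of $X$ with tame coefficients bounded by $C\eta$, where $C$ does not depend on $K$. Define $O(1)X$ in the same way. Since $\ell,\alpha,s$ are $O(\eta)$ on $\cU$, we have shown
\begin{equation}\label{eq:lin}
e_1\equiv O(1)X,\qquad e_2\equiv-(\ell-\vartheta\alpha)+O(\eta)X,\qquad e_3\equiv a(\ell-\vartheta\alpha)+O(\eta)X .
\end{equation}

\emph{Step 3: closing the system.} The quantities $A^{-1}$, $\bar m$, $c_2$, $a_K$, and $m^{K-1}$ are bounded independently of $K$. For $a_K$ this holds after shrinking $\eta_K$, since $a_K\in[0,1]$ at $\lambda=\lambda_*$.

Take $V=z$ and $V=z'$ in \eqref{eq:key}. Both vectors have norm below $\eta$, so $\delta_1,\delta_2\equiv O(\eta)X$. Then \eqref{eq:e3} and \eqref{eq:lin} give $\ell-\vartheta\alpha\equiv O(\eta)X$, and hence $e_2\equiv O(\eta)X$. Taking $V=m_*$ in \eqref{eq:key} now gives $\alpha\equiv O(\eta)X$. Altogether, $X\equiv MX$ for a tame $4\times4$ matrix with $\|M\|\le C\eta$. Choose $\eta<1/(2C)$. Then $(I-M)^{-1}$ is tame, and so $X\equiv0$.

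By \eqref{eq:key}, $z$ has kernel $S$. Moreover $\ntr(S\omega_K)\equiv\ntr(S\omega_{K-1})\equiv s$ and $q_K\equiv q+s$. Take $V=\int\nabla h(y_t)\,dt$. Up to bounded rank its Jacobian is $Z\omega_K$, where $Z=\int t\,\nabla^2h(y_t)\,dt$. Lemma~\ref{lem:wick}(iii) and \eqref{eq:id} with $F=\xi''$ give
\[
h(m^K)-h(m_*)=\ip{V,z}\equiv\int_q^{q_K}(1-r)\xi''(r)\,dr .
\]
Adding Lemma~\ref{lem:amp}(c), we get $h\equiv a\xi'(q)+\int_q^1(1-r)\xi''(r)\,dr=\xi(1)-\xi(q)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:corr}]
Fix $\eta$ as in Lemma~\ref{lem:close}. By Lemmas~\ref{lem:energy}, \ref{lem:conc}, and~\ref{lem:amp}, the pair $(\|m^k\|^2,h(m^k))$ concentrates at
\[
\Big(q_k,\ \xi(1)-\xi(q)-\int_{q_k}^1(1-r)\xi''(r)\,dr\Big),
\]
with $q_k$ evaluated at $\lambda_*$. By \eqref{eq:qk}, this tends to $(q,a\xi'(q))$ as $k\to\infty$. If $q=0$, this says that $m^k$ is close to $m_*=0$. If $q>0$, the same conclusion follows by rescaling $m^k$ to norm $\sqrt q$ and using the quadratic bound in Lemma~\ref{lem:tap}. So we can fix $K$, and then $\eta_K\le\eta$, such that
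\[
w=8\big(\ell^2/\eta_K^2+\|z\|^2/\eta^2+\|z'\|^2/\eta^2\big)
\]
satisfies $\mu(w\ge1/2)\le e^{-cN}$. Note that $\{w<8\}\subseteq\cU$.

Now carry out the construction for $(\beta h,\beta^2\xi)$ with $\beta$ near $1$. Keep $K$, $\eta$, and $\eta_K$ fixed, take $q=q_\beta$, and define $\lambda_*$ by the formula in Lemma~\ref{lem:energy}. The proofs of Lemmas~\ref{lem:amp} and~\ref{lem:close} use only (R1), (R2), Lemma~\ref{lem:tap}, and positivity of the denominators in \eqref{eq:iter}. These all hold uniformly for $\beta$ near $1$. The proofs build their vector fields by a fixed finite sequence of tame operations. We thus obtain $w_\beta$ and $V_\beta$, jointly tame in $(x,\beta)$, such that
\[
\beta h-\beta^2\big(\xi(1)-\xi(q_\beta)\big)=\cS_\beta V_\beta+o(1)\quad\text{on }\{w_\beta<8\},
\]
where $\cS_\beta$ is the operator $\cS$ for $\beta h$.

Multiply $V_\beta/\beta$ by a cutoff equal to $1$ on $\{w_\beta\le4\}$ and to $0$ on $\{w_\beta\ge5\}$, and let $u_\beta$ be the tangent part of the product. Then \eqref{eq:stein} gives Definition~\ref{def:corr}(i). Part (ii) holds on a small enough interval, because $|w_\beta-w|=O(|\beta-1|)$ and $\mu_{\beta h}\le e^{O(N|\beta-1|)}\mu$.
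\end{proof}

\section{Necessity of the non-shattering condition}\label{sec:converse}

We test the weak Poincar\'e inequality on the iterates $m^k$. Their Jacobians become small, so their variances must become small too.

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
By Proposition~\ref{prop:reg}, we may work on events of probability $1-o(1)$ on which $h$ is regular and \eqref{eq:WPI} holds. Let $V$ be a tame vector on $\Sp$, and let $\mathsf g$ be a standard Gaussian vector. Apply \eqref{eq:WPI} to the real and imaginary parts of $e^{it\ip{\mathsf g,V}}$, and average over $\mathsf g$. The left side becomes $t^2\Tr\Cov_\mu(V)+O(t^4)$. Letting $t\to0$ slowly gives
\begin{equation}\label{eq:vec}
\Tr\Cov_\mu(V)\le C\,\E_\mu\ntr(DV^\top DV)+o(1),
\end{equation}
with $C$ independent of $V$.

Let $Q_N=\|\E_\mu x\|^2$. Applying \eqref{eq:WPI} to linear functions shows that the overlap $\ip{x,x'}$ of two independent samples is $Q_N+o(1)$ in probability. Gaussian integration by parts gives
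\[
\E\,\E_\mu\lambda=1+\xi'(1)-\E\,\E_{\mu^{\otimes2}}\big[\ip{x,x'}\xi'(\ip{x,x'})\big].
\]
By Lemma~\ref{lem:energy} and uniform integrability,
\begin{equation}\label{eq:lam}
\lambda_*=1+\xi'(1)-\lim_N\E[Q_N\xi'(Q_N)].
\end{equation}

Evaluate the $q_k$ at $\lambda_*$, so that $q_{k+1}=\varphi(q_k)$ with $\varphi(r)=1-(\lambda_*-\xi'(1)+\xi'(r))^{-1}$. Suppose the first $k$ denominators are positive. By Lemma~\ref{lem:amp}, $\|m^k\|^2\equiv q_k$, and $\ip{v,x-m^k}\equiv0$ for any unit vectors $v$ that do not depend on $x$. Lemma~\ref{lem:conc} then gives
\begin{equation}\label{eq:var}
0\le\Tr\Cov_\mu(m^k)=q_k-Q_N+o(1).
\end{equation}
So $q_k\in[0,1]$, and by \eqref{eq:lam} the next denominator is at least $1$. By induction, the iteration is defined for all $k$. Since $q_1<q_0$ and $\varphi$ is non-decreasing, $q_k$ decreases to a fixed point $q\in[0,1)$. Moreover $\varphi(r)<r$ on $(q,1]$, since $\varphi(r)\ge r$ would force $q_k\ge r$ for all $k$.

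Combining \eqref{eq:vec}, \eqref{eq:var}, and Lemma~\ref{lem:wick}(i), we get
\begin{equation}\label{eq:prod}
q_k-Q_N\le C\prod_{j<k}\varphi'(q_j)+o(1),\qquad Q_N\le q+o(1).
\end{equation}
If $\varphi'(q)=0$, the product tends to $0$ as $k\to\infty$. Otherwise $\log\varphi'$ is Lipschitz on $[q,1]$. The mean value theorem and $\sum_j(q_j-q_{j+1})\le1$ then bound the product by $C'(q_k-q_{k+1})$, so it again tends to $0$. In this second case \eqref{eq:prod} also gives $0<q_k-q\le CC'(q_k-q_{k+1})$, which forces $\varphi'(q)<1$.

In both cases $Q_N\to q$, so $\lambda_*=1+\xi'(1)-q\xi'(q)$. With this value, the statements $\varphi(q)=q$, $\varphi'(q)<1$, and $\varphi(r)<r$ on $(q,1)$ are the three parts of \eqref{eq:NS}.
\end{proof}

\begin{thebibliography}{HMRW24}\small
\bibitem[AMS23]{AMS23} A.~El Alaoui, A.~Montanari, M.~Sellke. Shattering in pure spherical spin glasses. arXiv:2307.04659.
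\bibitem[B\v CNS22]{BCNS22} D.~Belius, J.~\v Cern\'y, S.~Nakajima, M.~Schmidt. Triviality of the geometry of mixed $p$-spin spherical Hamiltonians with external field. \emph{J. Stat. Phys.}, 2022. arXiv:2104.06345.
\bibitem[BFG15]{BFG15} F.~Bekerman, A.~Figalli, A.~Guionnet. Transport maps for $\beta$-matrix models and universality. \emph{Comm. Math. Phys.}, 2015.
\bibitem[BJ24]{BJ24} G.~Ben Arous, A.~Jagannath. Shattering versus metastability in spin glasses. \emph{Comm. Pure Appl. Math.}, 2024.
\bibitem[Bol14]{Bol14} E.~Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. \emph{Comm. Math. Phys.}, 2014.
\bibitem[Cha07]{Cha07} S.~Chatterjee. Stein's method for concentration inequalities. \emph{Probab. Theory Related Fields}, 2007.
\bibitem[Che13]{Che13} W.-K.~Chen. The Aizenman--Sims--Starr scheme and Parisi formula for mixed $p$-spin spherical models. \emph{Electron. J. Probab.}, 2013.
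\bibitem[CHS93]{CHS93} A.~Crisanti, H.~Horner, H.-J.~Sommers. The spherical $p$-spin interaction spin-glass model: the dynamics. \emph{Z. Phys. B}, 1993.
\bibitem[DHMR26]{DHMR26} H.~Du, B.~Huang, S.~Mohanty, A.~Rajaraman. Sampling from the Sherrington--Kirkpatrick model up to criticality. arXiv:2610.17717.
\bibitem[GJ19]{GJ19} R.~Gheissari, A.~Jagannath. On the spectral gap of spherical spin glass dynamics. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 2019.
\bibitem[GS14]{GS14} A.~Guionnet, D.~Shlyakhtenko. Free monotone transport. \emph{Invent. Math.}, 2014.
\bibitem[HLY26]{HLY26} Z.~Hou, J.~Liu, Y.~Yu. Simulated annealing and weak Poincar\'e inequalities with inverse-polynomial accuracy for the Sherrington--Kirkpatrick model. arXiv:2610.09882.
\bibitem[HMP24]{HMP24} B.~Huang, A.~Montanari, H.~T.~Pham. Sampling from spherical spin glasses in total variation via algorithmic stochastic localization. arXiv:2404.15651.
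\bibitem[HMRW24]{HMRW24} B.~Huang, S.~Mohanty, A.~Rajaraman, D.~X.~Wu. Weak Poincar\'e inequalities, simulated annealing, and sampling from spherical spin glasses. arXiv:2411.09075.
\bibitem[HS23]{HS23} B.~Huang, M.~Sellke. Strong topological trivialization of multi-species spherical spin glasses. arXiv:2308.09677.
\bibitem[KM12]{KM12} Y.-H.~Kim, E.~Milman. A generalization of Caffarelli's contraction theorem via (reverse) heat flow. \emph{Math. Ann.}, 2012.
\bibitem[LSS26]{LSS26} H.~Lee, J.~S.~Sandhu, J.~Shi. Potential Hessian Ascent IV: Sampling the Sherrington--Kirkpatrick model at $\beta<1$. arXiv:2609.30590.
\bibitem[Mos65]{Mos65} J.~Moser. On the volume elements on a manifold. \emph{Trans. Amer. Math. Soc.}, 1965.
\bibitem[Ope26]{Ope26} OpenAI. A spectral gap throughout the high-temperature Sherrington--Kirkpatrick phase. Preprint, 2026, github.com/openai/math.
\bibitem[SS24]{SS24} M.~Sawhney, M.~Sellke. Free energy universality of spherical spin glasses. arXiv:2408.13701.
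\bibitem[Tal96]{Tal96} M.~Talagrand. A new look at independence. \emph{Ann. Probab.}, 1996.
\bibitem[Tal06]{Tal06} M.~Talagrand. Free energy of the spherical mean field model. \emph{Probab. Theory Related Fields}, 2006.
\bibitem[VDN92]{VDN92} D.~Voiculescu, K.~Dykema, A.~Nica. \emph{Free Random Variables}. AMS, 1992.
\bibitem[Voi91]{Voi91} D.~Voiculescu. Limit laws for random matrices and free products. \emph{Invent. Math.}, 1991.
\end{thebibliography}

\appendix
\section{Regularity of the random Hamiltonian}\label{app}

We prove Proposition~\ref{prop:reg}, using three known results.
\begin{enumerate}[label=(F\arabic*)]
\item Under our assumptions on the disorder, $\frac1N\log\int e^{Nh}d\rho\to\mathsf P(\xi)$ in probability. Also $\max_\Sp h$ converges in probability to the same finite limit as for Gaussian disorder. This is \cite[Theorem 1.5]{SS24}, which builds on \cite{Tal06,Che13}.
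\item Let the disorder be Gaussian, with $0<\xi''(1)<\xi'(1)$. With probability tending to $1$, the only critical points of $h$ on $\Sp$ are one maximum and one minimum. The maximum value converges in probability to $\sqrt{\xi'(1)}$. The top eigenvalue of the spherical Hessian there converges in probability to a negative constant. This is \cite[Theorem 1.1]{BCNS22}.
\item For Gaussian or bounded disorder, a convex $L$-Lipschitz function $F$ of $J$ satisfies $\Pr[|F-\E F|>t]\le Ce^{-ct^2/L^2}$ \cite{Tal96}.
\end{enumerate}
Until Section~\ref{app:general}, the disorder is Gaussian or bounded. We show that each statement of Definition~\ref{def:reg} holds, with any fixed tolerance in place of $o(1)$, with probability $1-e^{-cN}$.

\subsection{Free energies and maxima}

The random quantities in (R1), (R3), and (R4) are convex and $O(N^{-1/2})$-Lipschitz in $J$. By (F3), it suffices to prove these statements in probability. Applying (F1) to each homogeneous part of $\pm h$ gives (R1). It also gives the bound on $\nabla^2h(0)$, which is a scaled GOE matrix in the Gaussian case. Applying (F1) with coefficients $\gamma_p(\beta+tp)$, with signs absorbed into the disorder, gives (R3). The limit of the maximum in (R4) follows from (F1) and (F2) for the mixture $\xi(r\,\cdot)$. It remains to prove \eqref{eq:pair}.

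\parhead{Gaussian disorder.}
By (F2) and (R1), $h$ is strongly concave on a cap of fixed radius around the maximizer $m_r$. There is no other local maximum, so the maximum of $h$ outside the cap is attained on its boundary. Hence $h(m)\le h(m_r)-2c_r\|m-m_r\|^2$ on $\{\|m\|^2=r\}$, for a deterministic $c_r>0$. This gives \eqref{eq:pair}.

\parhead{Bounded disorder.}
Let $h^G$ denote the Gaussian model. We show that $M_r(h)\le\E M_r(h^G)+o(1)$ with high probability, with the same $c_r$.

Let $n=\lceil N^{9/10}\rceil$. For any pair $(m,m')$ there is a set $\mathcal I$ of $n$ coordinates outside which all entries of both vectors are at most $b=\sqrt{2/n}$ in absolute value. Round the restrictions of $m,m'$ to $\mathcal I$ to points $v,v'$ of an $N^{-P}$-net. There are $e^{O(n\log N)}$ triples $(\mathcal I,v,v')$.

For a fixed triple, let $\mathcal X$ be the set of pairs $(v+u,v'+u')$, with $u,u'$ supported off $\mathcal I$, whose norms are within $N^{-P}$ of $\sqrt r$. Let $\mathcal X_b$ be the subset on which $\|u\|_\infty,\|u'\|_\infty\le b$, and discard triples for which it is empty. By (F3) and a union bound, it suffices to show that the expected maximum of the objective in \eqref{eq:pair} over $\mathcal X_b$ is at most $\E M_r(h^G)+o(1)$, uniformly over triples.

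First replace by Gaussians all $J_I$ that have at least two indices outside $\mathcal I$, counted with multiplicity. Put $p_i=|v_i|+|v_i'|$ for $i\in\mathcal I$, and $p_i=b$ otherwise. On $\mathcal X_b$, the coefficient of $J_I$ in $N$ times the objective is at most $C\sqrt N\prod_{i\in I}p_i$. Over the replaced entries, the cubes of these bounds sum to $O(N^{3/2}(Nb^3)^2)=O(N^{4/5})$. Approximate the maximum of $N$ times the objective by a soft maximum over an $N^{-P}$-net, at inverse temperature $\log^2N$. This costs $O(N/\log N)$. Lindeberg's replacement then costs $O(N^{4/5}\log^4N)$. Both errors are $o(N)$.

Now enlarge $\mathcal X_b$ to $\mathcal X$. Two non-Gaussian terms remain. The first is $h(v)+h(v')$, which does not depend on $(u,u')$ and has mean zero. The second is $\ip{g,u}+\ip{g',u'}$, where $g,g'$ are the restrictions of $\nabla h(v),\nabla h(v')$ to $\mathcal I^c$. The pairs $(g_i,g_i')$ are independent and subgaussian at scale $N^{-1/2}$, with the same covariance as in the Gaussian model. So the Gram matrix of $(g,g')$ concentrates at the same value in both models.

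The rest of the objective is independent of $(g,g')$. Its law is invariant under orthogonal maps of $\R^{\mathcal I^c}$, and so is the set $\mathcal X$. Hence the expected maximum given $(g,g')$ is a Lipschitz function of $(g,g')$ that depends only on their Gram matrix. We may therefore replace $(g,g')$ by its Gaussian version at cost $o(1)$. What remains is the Gaussian maximum over $\mathcal X$, whose expectation is at most $\E M_r(h^G)+o(1)$.

\subsection{Traces of Hessians}

Fix $y_1,\dots,y_n$ in the unit ball, and let $W_i=\nabla^2h(y_i)$. We use the Frobenius norm on tuples of matrices. The linear map $J\mapsto(W_i)_i=\sum_IJ_IB_I$ has norm $O(N^{-1/2})$ and rank at most $nN^2$. Hence $\max_I\|B_I\|_F=O(N^{-1/2})$ and $\sum_I\|B_I\|_F^2=O(N)$.

On the event in (R1), all Hessians in the unit ball have norm at most a constant $L$, which we take large. Choose $\chi\in C_c^\infty(\R)$ equal to the identity on $[-L,L]$, and set $F=\Tr\prod_i\chi(W_i)$. By the Fourier representation of $\chi$, the first derivative of $F$ in $(W_i)_i$ is $O(\sqrt N)$, and the second and third derivatives are $O(1)$.

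By Lindeberg's replacement, $\E F$ is within $O(\sum_I\|B_I\|_F^3)=O(\sqrt N)$ of its Gaussian value. In the Gaussian model, the compressions of the $W_i$ to $\{y_1,\dots,y_n\}^\perp$ are jointly GOE, with covariances $\xi''(\ip{y_i,y_j})$. They are thus bounded linear combinations of $n$ independent GOE matrices. By asymptotic freeness \cite{Voi91}, $\E F/N$ equals the sum in (R2) up to $o(1)$, uniformly in the $y_i$.

For large $C_1$, the functions $F+C_1\sum_i\|W_i\|_F^2$ and $C_1\sum_i\|W_i\|_F^2$ are convex. On the convex set $\{\max_i\|W_i\|_F\le L\sqrt N\}$ they are $O(\sqrt N)$-Lipschitz. Extend them from this set to globally convex functions with the same Lipschitz bounds, and let $\tilde F$ be the difference of the extensions. Each extension is $O(1)$-Lipschitz in $J$, so (F3) gives
\[
\Pr\big[|\tilde F-\E\tilde F|>\eps N\big]\le Ce^{-c\eps^2N^2}.
\]
On the event in (R1) we have $\tilde F=F=\Tr\prod_iW_i$. This event has probability $1-e^{-cN}$, so $\E\tilde F=\E F+o(N)$. A union bound over an $\eps$-net of tuples $(y_i)$, of size $e^{O_\eps(N)}$, proves (R2) on the net. By (R1) it extends to the whole ball, with tolerance $O(\eps)$.

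\subsection{General disorder and the choice of events}\label{app:general}

For general disorder, split each $J_I$ into its centered truncation at a large constant level and a centered remainder. The variance of the remainder is as small as we wish. After normalization the remainder satisfies our moment assumption, unless it is zero. Apply (F1) to each of its homogeneous parts, with both signs. It follows that for every $\eps>0$ there is a model $h'$, with bounded disorder and the same $\xi$, such that $\sup_{\|x\|\le1}|h-h'|\le\eps$ with probability $1-o(1)$. Under (R1), whose constant does not depend on the truncation level, each quantity in Definition~\ref{def:reg} is Lipschitz in this norm. The constants $c_r$ come from the Gaussian model and do not depend on the level either. So each statement holds for $h$, with any fixed tolerance, with probability $1-o(1)$.

Finally, countably many of these statements imply the rest. Given (R1), the limits in (R3) and (R4) extend from rational parameters by equicontinuity. The second paragraph of the proof of Lemma~\ref{lem:tap} shows that \eqref{eq:pair} at one radius implies it, with a smaller constant, on a deterministic neighborhood of that radius. Countably many such neighborhoods cover all the radii in (R4). Enumerate the resulting statements. Let $E_{j,N}$ be the set of Hamiltonians of the form \eqref{eq:H}, rescaled, that satisfy (R1) with a fixed large constant and the first $j$ statements with tolerance $1/j$. These sets have both required properties. \qed

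\end{document}
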